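\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem,esint}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathsf B}\newcommand{\cS}{\mathcal S}\newcommand{\mb}{\mathbf}
\newcommand{\CO}{\mathrm{CO}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\row}{row}\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\op}{op}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
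\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem*{remarks*}{Remarks}

\title{Optimal fractal uncertainty in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit set of a convex cocompact group has a fractal uncertainty principle with the best possible exponent, against an arbitrary set of frequencies, if the group has algebraic entries and its noncyclic subgroups are Zariski dense. Such groups are dense among Schottky groups in every dimension. For them we obtain the spectral gap conjectured by Jakobson and Naud, and Fourier restriction in the sharp range. The key step is a self-improving bound for weighted fast Fourier transforms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
A fractal uncertainty principle (FUP) limits how much of a function can lie on a fractal set $\mb X$ when its Fourier transform lies on a fractal set $\mb Y$. Bourgain and Dyatlov \cite{BD18} proved such a bound for porous subsets of $\R$, and Cohen \cite{Cohen} extended it to $\R^d$ under a line porosity hypothesis. These theorems gain a factor $h^\beta$ with a very small exponent $\beta$. In scattering theory $\mb X$ is the limit set of a hyperbolic manifold and $\beta$ gives the size of a spectral gap, so one wants the true value of $\beta$. We find it for a class of limit sets which exists in every dimension.

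Let $G=\SO_0(d+1,1)$ act on $\mathbb H^{d+1}$ and on its boundary $\R^d\cup\{\infty\}$. Throughout, $\Gamma\subset G$ is a torsion free, non-elementary, convex cocompact group which is not cocompact. We conjugate so that its limit set $\Lambda$ is a compact subset of $\R^d$, and we let $\delta\in(0,d)$ be the dimension of $\Lambda$. A set $\mb Y\subset\R^d$ \emph{has dimension at most $\delta'$} with constant $C_{\mb Y}$ if, for all $1\le\rho\le R$, its intersection with any $R$-ball is covered by $C_{\mb Y}(R/\rho)^{\delta'}$ balls of radius $\rho$. The hypotheses on $\Gamma$ below are explained in \S\ref{sec:hyp}.

\begin{theorem}\label{thm:FUP}
Suppose that
\begin{itemize}
\item $\Gamma$ is algebraic and strongly dense, and $\mb X=\Lambda+\B_h$,
\item $\mb Y\subset[-h^{-1},h^{-1}]^d$ has dimension at most $\delta'$.
\end{itemize}
For each $\varepsilon>0$ there is $C=C(\Gamma,\delta',C_{\mb Y},\varepsilon)$ such that for $0<h<1$ and $f\in L^2(\R^d)$,
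\begin{equation}\label{eq:FUP}
\supp\hat f\subset\mb Y\ \Longrightarrow\ \|f1_{\mb X}\|_2\le C\,h^{\frac12(d-\max(\delta,\delta'))-\varepsilon}\,\|f\|_2 .
\end{equation}
\end{theorem}

The exponent is sharp whenever $\mb Y$ is a union of about $h^{-\delta'}$ disjoint unit balls. To see this, test \eqref{eq:FUP} with $\hat f$ a bump inside one of the balls, and with $\hat f=e^{-ix_0\cdot\xi}1_{\mb Y}$ where $x_0\in\Lambda$. No porosity is required of $\mb Y$. It may be a hyperplane or a generalized arithmetic progression.

\subsection{The hypotheses on the group}\label{sec:hyp}
We call $\Gamma$ \emph{algebraic} if some conjugate of it consists of matrices with algebraic entries. Following \cite{BGGT}, we call it \emph{strongly dense} if every noncyclic subgroup is Zariski dense in $G$. This says that no noncyclic subgroup preserves a proper subsphere of the boundary, and it is automatic for $d=1$.

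\begin{proposition}\label{prop:examples}
For every $d\ge1$ and $k\ge2$, algebraic strongly dense groups are dense in the space of Schottky subgroups of $G$ of rank $k$.
\end{proposition}

\begin{remarks*}\leavevmode
\begin{enumerate}[label=\arabic*.,leftmargin=*]
\item Some condition on subspheres is necessary. If $\Lambda$ contains a circle, take $f$ concentrated on a $1\times h\times\dots\times h$ tube tangent to it. Then $\delta'=d-1$ and $\|f1_{\mb X}\|_2\gtrsim h^{1/4}\|f\|_2$, so \eqref{eq:FUP} fails if $\delta<d-\frac12$.
\item Both hypotheses are used only in Lemma \ref{lem:escape}. We do not know whether algebraicity can be removed.
\end{enumerate}
\end{remarks*}

\subsection{Two applications}
The resonances of $\Gamma\backslash\mathbb H^{d+1}$ are the poles of the meromorphic continuation of $(-\Delta-s(d-s))^{-1}$. The leading one is at $s=\delta$. Jakobson and Naud \cite{JN} conjectured, in the case of surfaces, that $\delta/2$ is the infimum of those $\sigma$ for which $\{\Re s>\sigma\}$ contains finitely many resonances. We prove the upper bound in this conjecture for our groups, in all dimensions. We prove nothing about the lower bound.

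\begin{theorem}\label{thm:gap}
If $\Gamma$ is algebraic and strongly dense, then for every $\varepsilon>0$ the manifold $\Gamma\backslash\mathbb H^{d+1}$ has finitely many resonances with $\Re s>\delta/2+\varepsilon$.
\end{theorem}

The freedom to choose $\mb Y$ also gives a restriction theorem. Let $\mu$ be the $\delta$-dimensional Hausdorff measure on $\Lambda$, which is a smooth multiple of the Patterson--Sullivan measure.

\begin{theorem}\label{thm:restr}
If $\Gamma$ is algebraic and strongly dense, then
\[
\|\widehat{f\mu}\|_{L^q(\R^d)}\le C_q\|f\|_{L^2(\mu)}\qquad\text{for all }q>2d/\delta .
\]
\end{theorem}

The estimate is false for $q<2d/\delta$, because $\int_{\B_R}|\hat\mu|^2\gtrsim R^{d-\delta}$.

\subsection{Prior work}
Dyatlov and Zahl \cite{DZ} reduced spectral gaps to FUP. Dolgopyat's method shows that there are finitely many resonances in $\Re s>\delta-\varepsilon_0$ for some small $\varepsilon_0$, see Naud \cite{Naud} and Stoyanov \cite{Stoyanov}. Backus, Leng and Tao \cite{BLT} proved a higher dimensional FUP by this method. For surfaces, Bourgain and Dyatlov obtained the half plane $\Re s>\frac12-\varepsilon_0$ in \cite{BD18}, and made the gain over $\delta$ depend only on $\delta$ in \cite{BD17}. Cohen and Dyatlov \cite{CD} recently obtained a gap of size $\frac1{40}$ when $\delta=\frac12$, where the conjectured size is $\frac14$. For $d\ge2$, the methods of Han and Schlag \cite{HS} and Cohen \cite{Cohen} give small exponents for product sets and line porous sets. Jin, Zhang and Zhang \cite{JZZ} made Cohen's exponent explicit and applied it to quasi-Fuchsian groups.

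The Stein--Tomas argument for fractal measures, due to Mockenhaupt \cite{Mock}, gives at best $q>(4d-2\delta)/\delta$. Measures with the range of Theorem \ref{thm:restr} were built by random constructions, see {\L}aba and Wang \cite{LW} and the references there.

We borrow several ideas. Submultiplicativity over scales was used for discrete Cantor sets by Dyatlov and Jin \cite{DJ}. Fourth moments enter FUP in \cite{DZ,CD}. Deriving Fourier decay for M\"obius maps from sum-product estimates is due to Bourgain and Dyatlov \cite{BD17}, and was done for $d=2$ by Li, Naud and Pan \cite{LNP}. Lemma \ref{lem:escape} follows the escape from subvarieties in the work of Bourgain and Gamburd \cite{BG}.

\subsection{Outline of the proof}
As in the fast Fourier transform, the matrix $(e^{ix\cdot y})$ factors into one small matrix per scale. Multiplying their norms loses a fixed amount at each scale, and we must show that these losses do not add up. We enlarge the problem by inserting arbitrary weights in the factors. The weights may depend on the local shape, size and orientation of $\Lambda$, but only in a Lipschitz way. Let $\gamma$ be the worst exponent by which such a product exceeds the size of its rows and columns. We show that $\gamma$ is essentially zero in three steps.
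\begin{enumerate}[label=\arabic*.]
\item \emph{Splitting.} A tiny rotation and dilation of $\Lambda$ does not change the factors, but it randomizes a phase between them. A fourth moment computation then splits the product into a part with small norm, and a part whose rows are small for most rotations and dilations.
\item \emph{Spreading.} Zooming in on $\Lambda$ along a random path of positive entropy produces a rotation and dilation that is almost uniformly distributed. So the preceding scales supply the randomness needed in the first step.
\item \emph{Self-improvement.} Both parts are again weights of the allowed kind. Applying the definition of $\gamma$ to them gives a bound with a smaller exponent.
\end{enumerate}

\subsection{Outline of the paper}
In \S\ref{sec:weights} we define weights, state the splitting and spreading steps, and carry out the self-improvement. Spreading is proved in \S\ref{sec:spread} and splitting in \S\ref{sec:split}. In \S\ref{sec:finish} we deduce Theorems \ref{thm:FUP}, \ref{thm:gap} and \ref{thm:restr}. Appendix \ref{sec:app} contains a geometric lemma and the proof of Proposition \ref{prop:examples}.

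\subsection{Notation}
We use $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$, and $\B_r$ is the ball of radius $r$ about $0$. Floors of vectors are taken coordinatewise. In the upper half space model we put $o=(0,1)$, and for $g\in G$ we write $go=(x(g),t(g))$ and $|g|=\dist(o,go)$. The subgroup $N\subset G$ consists of translations. The subgroup $\CO=\R_{>0}\times\SO(d)$ consists of linear conformal maps, and carries a bi-invariant metric and Haar measure $d\alpha$. A positive number also denotes the corresponding dilation. Constants $C$ depend only on $\Gamma$ unless we say otherwise. We use Sullivan's theorems \cite{Sul} that $\mu$ is $\delta$-regular and that $\#\{a\in\Gamma:|a|\le K\}\le Ce^{\delta K}$. From now on $\Gamma$ is algebraic and strongly dense.

\section{Weighted fast Fourier transforms}\label{sec:weights}

\subsection{States}
A \emph{state} is a point of $\cS=N\backslash G$. It describes a copy $g\Lambda$ of the limit set, up to translation. For $s=Ng$ and $a\in\Gamma$ put
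\[
t(s)=t(g),\qquad x(s,a)=x(ga)-x(g).
\]
The group $\CO$ acts on $\cS$ on the left, commuting with the right action of $\Gamma$, and $x(\alpha s,a)=\alpha\,x(s,a)$. Give $\cS$ a $\CO$-invariant Riemannian metric.

Fix a large constant $C_0$, specified in \S\ref{sec:discrete}, and let $\cS_0$ be the compact set $\{C_0^{-1}\le t(s)\le C_0\}$. A \emph{ratio} is a number in $\{\frac12,\frac14,\dots\}$. A pair $(s,a)$ is \emph{$r$-admissible} if
\[
s\in\cS_0,\qquad r^{-1}sa\in\cS_0,\qquad |x(s,a)|\le C_0(1-r).
\]
Passing from $s$ to $r^{-1}sa$ magnifies the piece of size $r$ located at $x(s,a)$. Given ratios $r_1,\dots,r_n$, a state $s=s_0$ and a word $\mb a=(a_1,\dots,a_n)$, we always write
\[
s_j=r_j^{-1}s_{j-1}a_j,\qquad x_j=x(s_{j-1},a_j).
\]
The word is \emph{admissible at $s$} if each $(s_{j-1},a_j)$ is $r_j$-admissible. Words act through their products, so that $x(s,\mb a)=\sum_j r_1\cdots r_{j-1}x_j$. It follows that the product of an admissible word is $(r_1\cdots r_n)$-admissible. The next lemma is proved in \S\ref{sec:geom}.

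\begin{lemma}\label{lem:geom}\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $(s,a)$ is $r$-admissible then $|a|=\log(1/r)+O(1)$, so there are at most $Cr^{-\delta}$ such $a$. For fixed $s$, at most $C$ of them have $x(s,a)$ in a given $r$-ball.
\item If $(s,a)$ is $r$-admissible, then $s'\mapsto r^{-1}s'a$ and $s'\mapsto x(s',a)$ are $C$-Lipschitz on the $C^{-1}$-neighborhood of $s$.
\item Given $r_1,\dots,r_n$, an element of $\Gamma$ is the product of at most $C^n$ words that are admissible at some state.
\end{enumerate}
\end{lemma}

\subsection{Weights}
A \emph{grid cube} of side $r^{-1}$ is a level set of the map $y\mapsto\lfloor ry\rfloor$ on $\Z^d$.

\begin{definition}
A \emph{weight} of length $n$ and ratio $r=r_1\cdots r_n$ is a function $W(s,\mb a,y)$ on $\cS\times\Gamma^n\times\Z^d$ which vanishes unless $\mb a$ is admissible at $s$. It is \emph{simple} if $n=1$. With $Q$ ranging over grid cubes of side $r^{-1}$, put
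\begin{gather*}
\row(W)=\sup_{s,y}\sum_{\mb a}|W|^2,\qquad \col(W)=\sup_{s,\mb a,Q}\sum_{y\in Q}|W|^2,\\
\op(W)=\sup_{s,Q}\Big\|\big(W(s,\mb a,y)e^{ix(s,\mb a)\cdot y}\big)_{y\in Q,\ \mb a\in\Gamma^n}\Big\|^2_{\ell^2\to\ell^2}.
\end{gather*}
Let $\Lip(W)$ be the supremum over $\mb a,y$ of the Lipschitz constant in $s$. The \emph{product} of weights $W_j$ with ratios $r_j$ is
\[
(W_1\star\dots\star W_m)(s,\mb a_1,\dots,\mb a_m,y)=\prod_jW_j(s_{j-1},\mb a_j,y_j),\qquad y_j=\lfloor r_1\cdots r_{j-1}y\rfloor .
\]
\end{definition}

By Lemma \ref{lem:geom}(c), the admissible words of length $n$ split into $C^n$ classes on which the product map is injective. Restricting $W$ to one class gives a simple weight, which we call a \emph{piece} of $W$. All four quantities can only decrease on passing to a piece, and $\op(W)$ is at most the sum of $\op$ over the pieces.

Expanding the exponential in a power series gives the following fact.

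\begin{lemma}\label{lem:schur}
If $u_k,v_l\in\R^d$ have norm at most $K$, then multiplying the entries of a matrix by $e^{iu_k\cdot v_l}$ increases its norm by a factor of at most $e^{dK^2}$.
\end{lemma}

\begin{lemma}\label{lem:prod}
Let $W=W_1\star\dots\star W_m$. Then $\row$ and $\col$ are submultiplicative, and $\op(W)\le C^m\prod\op(W_j)$. If all $\row(W_j)\le1$, then $\Lip(W)\le Cm\max_j(1+\Lip(W_j))$.
\end{lemma}
\begin{proof}
For $\row$, sum over $\mb a_m$ first, and for $\col$, sum over $y_1$ first. The Lipschitz bound follows from Lemma \ref{lem:geom}(b), applied to the partial products of an admissible word. For $\op$, note that
\[
x(s,\mb a)\cdot y=\sum_jx_j\cdot y_j+\sum_j x_j\cdot(r_1\cdots r_{j-1}y-y_j).
\]
By Lemma \ref{lem:schur} we may drop the second sum at a cost of $C^m$. What remains is the matrix of $T_1\cdots T_m$, where
\begin{equation}\label{eq:Tj}
(T_jf)(\mb a_1,\dots,\mb a_{j-1},y_j)=\sum_{\mb a_j}W_j(s_{j-1},\mb a_j,y_j)\,e^{ix_j\cdot y_j}f(\mb a_1,\dots,\mb a_j,y_{j+1}).
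\end{equation}
This operator is block diagonal in $(\mb a_1,\dots,\mb a_{j-1},y_{j+1})$, and so $\|T_j\|^2\le\op(W_j)$.
\end{proof}

Our main estimate says that in a long product, $\op(W_j)$ can be replaced by the size of the rows and columns.

\begin{theorem}\label{thm:weights}
Let $\varepsilon>0$, let the ratio $r$ be small in terms of $\varepsilon$ and $\Gamma$, and let $A\geq1$. Suppose $W_1,\dots,W_m$ are simple weights of ratio $r$ with
\begin{equation}\label{eq:class}
\row(W_j)\le1,\qquad\col(W_j)\le c_j,\qquad\Lip(W_j)\le A,\qquad c_j\ge1.
\end{equation}
Then $\op(W_1\star\dots\star W_m)\le C(r,A)\,r^{-\varepsilon m}\prod_jc_j$.
\end{theorem}

Since $|W_j|\le1$, we may always assume $c_j\le r^{-d}$.

\subsection{Splitting and spreading}
Put $p=d+3$.

\begin{proposition}[Splitting]\label{prop:split}
Let $0<\eta\le\frac14$ and let $\rho$ be a small ratio. Let $U_1,\dots,U_{2p}$ be simple weights of ratio $\rho$ with $\row(U_j)\le1$ and $\Lip(U_j)\le\rho^{-1}$. Suppose that
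\[
\omega_j\ge\op(U_j),\qquad\omega_j\ge\rho^{-3\eta}\max(1,\col(U_j)),
\]
and put $\Omega=\prod\omega_j$. Then $U=U_1\star\dots\star U_{2p}$ is a sum of weights $U^\flat+U^\sharp$ with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Both have $\row\le1$, $\col\le\col(U)$ and $\Lip\le C(\rho)$.
\item $\op(U^\flat)\le C\rho^\eta\Omega$.
\item For each $y$ there is $F_y:\cS\to[0,1]$, with Lipschitz constant at most $\rho^{-C_d}$, such that for all $s$
\[
\sum_{\mb a}|U^\sharp(s,\mb a,y)|^2\le F_y(s),\qquad\int_{\CO}F_y(\alpha s)\,d\alpha\le C\rho^{2\eta}.
\]
\end{enumerate}
\end{proposition}

A \emph{cell} is a subset of $\cS_0$ with diameter at most a small constant depending on $\Gamma$. For cells $\mathsf c,\mathsf c'$, say that $a$ \emph{leads from $\mathsf c$ to $\mathsf c'$} if $(s,a)$ is $r$-admissible and $r^{-1}sa\in\mathsf c'$ for some $s\in\mathsf c$.

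\begin{proposition}[Spreading]\label{prop:spread}
For each $\eta>0$ there is $b_0$, and for each $b\geq1$ there is $M$, such that the following holds for small $r$. Let $\mathsf c_0,\dots,\mathsf c_M$ be cells. Let $a_1,\dots,a_M\in\Gamma$ be independent random elements, where $a_j$ always leads from $\mathsf c_{j-1}$ to $\mathsf c_j$ and takes each value with probability at most $r^\eta$. If $s_0\in\mathsf c_0$ and $F:\cS\to[0,1]$ is $r^{-b}$-Lipschitz, then
\[
\E\,F(s_M)\le r^{-b_0}\sup_s\int_{\CO}F(\alpha s)\,d\alpha+r .
\]
\end{proposition}

It is essential that $b_0$ does not depend on $b$.

\subsection{Proof of Theorem \ref{thm:weights}}
Fix $\theta\in(0,1)$. Let $\gamma(r)$ be the infimum of those $\gamma'\ge0$ for which \eqref{eq:class} implies, for every $A$,
\begin{equation}\label{eq:defgamma}
\op(W_1\star\dots\star W_m)\le C(r,A,\gamma')\,r^{-\gamma'm}\prod_jc_j^{1-\theta}.
\end{equation}
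The Hilbert--Schmidt norm gives $\gamma(r)\le d$. Let $\gamma=\limsup_{r\to0}\gamma(r)$. We prove that $\gamma\le4d\theta$, which is enough because $\theta$ is arbitrary. Suppose instead that $\gamma>4d\theta$.

\subsubsection{Parameters}
Put $\eta=\frac14\min(\gamma,1)$. Let $b_0$ be given by Proposition \ref{prop:spread} for $\eta/2$. Choose an integer $k$ with $2\eta k\ge b_0+2$, and let $M$ correspond to $b=C_dk$. Put
\[
L=M+2pk,\qquad\iota=\frac{\theta\eta}{50L}.
\]
Choose a ratio $r_0$ such that $\gamma(r_0)>\gamma-\iota$, such that $\gamma(r')<\gamma+\iota$ for all $r'\le r_0$, and such that $r_0^{-\iota}$ exceeds all constants depending only on $\Gamma$ that appear below. Let $A$ be arbitrary and consider weights $W_j$ of ratio $r_0$ satisfying \eqref{eq:class}. Finally let $\ell$ be large in terms of all of this data, and put $r=r_0^\ell$ and $\rho=r^k$.

\subsubsection{Blocks}
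Let $V$ be a piece of the product of $\ell$ consecutive weights, and let $c(V)$ be the product of their $c_j$. By Lemma \ref{lem:prod} and \eqref{eq:defgamma},
\begin{equation}\label{eq:block}
\begin{gathered}
\row(V)\le1,\qquad\col(V)\le c(V),\qquad\Lip(V)\le r^{-1},\\
\op(V)\le\omega(V):=r^{-\gamma-2\iota}c(V)^{1-\theta}.
\end{gathered}
\end{equation}
The same holds with $k\ell$ and $\rho$ in place of $\ell$ and $r$. Since $c(V)\le r^{-d}$ and $\gamma-d\theta\ge3\eta$, we also have
\begin{equation}\label{eq:omega}
\omega(V)\ge r^{-3\eta}c(V).
\end{equation}

Partition $\cS_0$ into finitely many cells of diameter at most $\sigma$, where $\sigma$ is small in terms of $A$ and $r_0$ but independent of $\ell$. We claim that for each cell $\mathsf c$ and each $y$,
\begin{equation}\label{eq:envelope}
\sum_a\sup_{s\in\mathsf c}|V(s,a,y)|^2\le2^\ell\le r^{-\iota}.
\end{equation}
Indeed, fix $s^*\in\mathsf c$. If a word is admissible at $s\in\mathsf c$, then $\dist(s_j,s_j^*)\le C\sigma$ for all $j$ by Lemma \ref{lem:geom}(b). So each factor $|W_j(s_{j-1},a_j,y_j)|^2$ is at most $|W_j(s^*_{j-1},a_j,y_j)|^2+CA\sigma$. The sum of this majorant over the $Cr_0^{-\delta}$ possible letters is at most $2$, and \eqref{eq:envelope} follows.

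Let $V'=V\min(1,r^{\eta/2}/|V|)$. This truncation does not increase $\row$, $\col$ or $\Lip$. The remainder $V-V'$ has at most $r^{-\eta}$ nonzero entries in each row, so Cauchy--Schwarz and \eqref{eq:omega} give
\begin{equation}\label{eq:heavy}
\op(V-V')\le r^{-\eta}c(V)\le r^{2\eta}\omega(V),\qquad\op(V')\le4\omega(V).
\end{equation}

\subsubsection{Decomposing a run of $L\ell$ weights}
Consider
\[
B=V_1\star\dots\star V_M\star U_1\star\dots\star U_{2p},
\]
where the $V_j$ are consecutive blocks of ratio $r$ and the $U_j$ are the next blocks of ratio $\rho$. Write $c(B)$ and $\omega(B)$ for the products of the values of $c$ and $\omega$ over these blocks. By \eqref{eq:block} and \eqref{eq:omega}, Proposition \ref{prop:split} applies to the $U_j$. Put
\[
B^\sharp=V_1'\star\dots\star V_M'\star U^\sharp,\qquad B^\flat=B-B^\sharp .
\]
Telescoping writes $B^\flat$ as a sum of $M+1$ products, each containing either some $V_j-V_j'$ or $U^\flat$. Lemma \ref{lem:prod} and \eqref{eq:heavy} give
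\begin{equation}\label{eq:flat}
\op(B^\flat)\le C_Lr^\eta\omega(B),\qquad\op(B^\sharp)\le C_L\,\omega(B).
\end{equation}
We claim that
\begin{equation}\label{eq:sharp}
\row(B^\sharp)\le r^{\eta/4}.
\end{equation}
Fix $s_0$ and $y$, and let $F=F_{y_{M+1}}$. Sort the words $(a_1,\dots,a_M)$ by the cells $\mathsf c_j$ containing $s_j$. For a given sequence of cells put
\[
\nu_j(a)=\sup\{|V_j'(s,a,y_j)|^2:s\in\mathsf c_{j-1},\ r^{-1}sa\in\mathsf c_j\}.
\]
These words contribute at most $\sum\nu_1(a_1)\cdots\nu_M(a_M)F(s_M)$ to the row sum. Each measure $\nu_j$ has atoms at most $r^\eta$, and total mass at most $r^{-\iota}$ by \eqref{eq:envelope}. If one of the masses is below $r^{\eta/2}$, the contribution is at most $r^{\eta/2-M\iota}$. Otherwise the normalized measures have atoms at most $r^{\eta/2}$, and Proposition \ref{prop:spread} bounds the contribution by
\[
r^{-M\iota}(Cr^{-b_0}\rho^{2\eta}+r)\le2r^{1-M\iota}.
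\]
The number of sequences of cells does not depend on $\ell$, and $M\iota\le\eta/50$. This proves \eqref{eq:sharp}.

\subsubsection{Self-improvement}
Let $m=nL\ell$. Fewer than $L\ell$ extra weights would only change the constant. At a cost of $C^m$ we may pass to pieces, and replace $W_1\star\dots\star W_m$ by a product $B_1\star\dots\star B_n$ of runs as above. Expand it into $2^n$ terms using $B_i=B_i^\flat+B_i^\sharp$.

If a term has at least $n/2$ factors $B_i^\flat$, then Lemma \ref{lem:prod} and \eqref{eq:flat} bound its $\op$ by $C_L^nr^{\eta n/2}\prod\omega(B_i)$.

Otherwise it has at least $n/2$ factors $B_i^\sharp$. The weights $\frac12B_i^\flat$ and $r^{-\eta/8}B_i^\sharp$ have $\row\le1$. They have $\col\le c(B_i)$ and $\col\le r^{-\eta/4}c(B_i)$ respectively. Their Lipschitz constants are bounded independently of $n$. Split them into pieces, at a cost of $C_L^n$, and apply \eqref{eq:defgamma} at the ratio $r^L$ with $\gamma'=\gamma+\iota$. Each factor $B_i^\sharp$ gains $r^{\eta/4}r^{-(1-\theta)\eta/4}=r^{\theta\eta/4}$. So the term has $\op$ at most $C'C_L^nr^{\theta\eta n/8}\prod\omega(B_i)$, with $C'$ independent of $n$.

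Since $C^m\le r_0^{-\iota m}$, and $C_L^n\le r_0^{-\iota m}$ for large $\ell$, we conclude that
\[
\op(W_1\star\dots\star W_m)\le C'\,r_0^{-(\gamma+4\iota-\theta\eta/8L)m}\prod_jc_j^{1-\theta}.
\]
This holds for every $A$, so $\gamma(r_0)\le\gamma+4\iota-\theta\eta/8L<\gamma-\iota$. This contradicts the choice of $r_0$. \qed

\section{Random products of M\"obius maps}\label{sec:spread}

This section proves Proposition \ref{prop:spread}. Here constants $C$ may depend on $M$, and $r$ is small in terms of $M$. The exponents $\kappa,k_0,b_0,b_1,b_2$ depend only on $\eta$ and $\Gamma$.

\subsection{Coordinates}\label{sec:coords}
For $s=Ng$ let $\mathrm b(s)=g^{-1}(\infty)$. If $(s,a)$ is $r$-admissible, we can write $ga=nrg'$ with $n\in N$ and $g,g',n$ bounded. Thus $a^{-1}$ sends $\mathrm b(s)$ to $\mathrm b(r^{-1}sa)$, and its spherical derivative is comparable to $r$ on a ball of fixed radius about $\mathrm b(s)$. Since cells are small, we can choose $\phi_j$ in a fixed compact subset of $G$, with $\phi_j\mathrm b(\mathsf c_j)\subset\B_{1/2}$, so that the independent random maps
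\[
g_j=\phi_ja_j^{-1}\phi_{j-1}^{-1}\qquad\text{satisfy}\qquad g_j(\B_2)\subset\B_1,\quad|Dg_j|\sim r\ \text{ on }\B_2 .
\]
Let $I\in G$ be the inversion in the unit sphere composed with a reflection. At time $j$, identify $s=Ng$ with the value and derivative $(w,\alpha)$ of $\phi_jg^{-1}I$ at $0$. The $\CO$-orbits become the sets where $w$ is constant, with the same Haar measure, and the $j$th step becomes
\begin{equation}\label{eq:step}
(w,\alpha)\mapsto(g_j(w),\ r^{-1}Dg_j(w)\alpha).
\end{equation}

A \emph{string} of length $L$ is a product $H=g_{i+L}\cdots g_{i+1}$. A \emph{bounded map} is a deterministic $\psi\in G$ with $|\psi|$ and $|D\psi|^{\pm1}$ at most $C$ on $\B_2$. To \emph{freeze} a string is to condition on it. If $e$ is a frozen string of length $L$, then $r^{-L}(\psi e-\psi e(0))$ is again a bounded map. Put
\[
\beta(g,z)=\nabla\log|Dg|(z),\qquad\text{so that}\qquad\beta(gg',z)=\beta(g',z)+Dg'(z)^{\mathsf T}\beta(g,g'z).
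\]
Let $E$ be the linear span of $\CO$. It is the simple algebra $\R$, $\C$ or $M_d(\R)$ according as $d=1$, $d=2$ or $d\ge3$, and $\CO$ lies in no proper affine subspace of it.

\subsection{Escape from subvarieties}
\begin{lemma}\label{lem:escape}
There are $k_0\in\mathbb N$ and $\kappa\in(0,\frac12)$ with the following property. Let $H$ be a string of length $k_0j$, let $\psi$ be a bounded map, and let $z\in\B_1$. Let $P$ be a polynomial of degree at most $d^2$ on $\R^d\times E\times\R^d$ whose restriction to $\R^d\times\CO\times\R^d$ has norm at least $1/C$. Then
\[
\P\Big(\big|P\big(\psi H(z),\ r^{-k_0j}D(\psi H)(z),\ \beta(\psi H,z)\big)\big|\le r^{j/\kappa}\Big)\le r^{\kappa j}.
\]
\end{lemma}
\begin{proof}
In the light cone model, $J=|Dg(z)|^{-1}$ and $Jg(z)$ are linear in the matrix $g$. So $J^2Dg(z)$ and $J\beta(g,z)$ are polynomial in $g$. Moreover $g\mapsto(g(z),Dg(z),\beta(g,z))$ maps an open subset of $G$ diffeomorphically onto $\R^d\times\CO\times\R^d$. Let $\mathcal P$ be the space of polynomial functions on $G$ of degree at most $2d^2$, and put $k_0=\dim\mathcal P$. Clearing denominators costs a factor $r^{O(j)}$. So it suffices to find $C_1,c>0$, independent of $j$, such that
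\begin{equation}\label{eq:escape}
\P\big(|f(u_{k_0}\cdots u_1)|\le r^{C_1j}\big)\le r^{cj}\qquad\text{for all unit vectors }f\in\mathcal P,
\end{equation}
where the $u_i\in\Gamma$ are the independent products of $j$ consecutive elements $a_l^{-1}$. A string determines each of its partial products up to $C$ choices, since it determines the image of $o$ under them up to bounded distance. Hence the atoms of $u_i$ are at most $Cr^{\eta j}$. All products that occur lie in $\Gamma_K=\{|u|\le K\}$, where $K=2k_0j\log(1/r)$.

Conjugate $\Gamma$ to have entries in a number field. By convex cocompactness, elements of $\Gamma_K$ have word length $O(K)$. So their entries have denominators and Galois conjugates of size $e^{O(K)}$. Let $\mathrm{ev}_u\in\mathcal P^*$ be evaluation at $u$. In a basis of monomials, the determinant of $k_0$ such vectors with $u\in\Gamma_K$ is therefore either zero or at least $e^{-O(K)}$. If $C_1$ is large, it follows that the vectors $\mathrm{ev}_u$ with $u\in\Gamma_K$ and $|f(u)|\le r^{C_1j}$ span a proper subspace of $\mathcal P^*$.

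The group $G$ acts on $\mathcal P^*$ with $g\,\mathrm{ev}_u=\mathrm{ev}_{gu}$. Let $\pi_i$ be the supremum of $\P(u_i\cdots u_1\mathrm{ev}_1\in\mathcal W)$ over subspaces $\mathcal W$ of dimension less than $i$. Then $\pi_1=0$. Let $1<i\le k_0$. A proper $G$-invariant subspace contains no evaluation, so we may assume that the stabilizer of $\mathcal W$ is a proper algebraic subgroup. By strong density it meets $\Gamma$ in a cyclic group, and each coset of that group has $O(K)$ elements in $\Gamma_K$. With $u_i'$ an independent copy of $u_i$, Cauchy--Schwarz gives
\begin{align*}
\P(u_i\cdots u_1\mathrm{ev}_1\in\mathcal W)^2&\le\P(u_{i-1}\cdots u_1\mathrm{ev}_1\in u_i^{-1}\mathcal W\cap u_i'^{-1}\mathcal W)\\
&\le\P(u_i^{-1}\mathcal W=u_i'^{-1}\mathcal W)+\pi_{i-1}\le CKr^{\eta j}+\pi_{i-1}.
\end{align*}
Induction on $i$ proves \eqref{eq:escape}.
\end{proof}

\subsection{Fourier decay}
We use the following sum-product theorem. Here $\det_E(x)$ is the determinant of multiplication by $x$ on $E$.

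\begin{theorem}[He--de Saxc\'e {\cite[Theorem 2.1]{HdS}}]\label{thm:HdS}
Given $\kappa_1>0$ there are $n_0,\epsilon,c>0$ such that the following holds for small $\Delta$. Let $A\in E$ be random with $|A|\le\Delta^{-\epsilon}$, and suppose that
\[
\P(|{\det}_E(A-x)|\le\Delta^\epsilon)\le\Delta^{\epsilon\kappa_1/2},\qquad\P(\dist(A,\mathcal W)\le\sigma)\le\Delta^{-\epsilon}\sigma^{\kappa_1}
\]
for all $x\in E$, all proper affine subspaces $\mathcal W$, and all $\sigma\ge\Delta$. If $A_1,\dots,A_{n_0}$ are independent copies of $A$ and $\lambda\in E^*$ has norm $\Delta^{-1}$, then
\[
|\E\,e^{i\lambda(A_{n_0}\cdots A_1)}|\le\Delta^c.
\]
\end{theorem}

After decreasing $c$, this extends to bounded independent $A_i$ with different laws, each satisfying the hypotheses. Indeed, by Cauchy--Schwarz, the $2^{n_0}$th power of the left side is at most the same expectation for the symmetrized variables $A_i-A_i'$. The average of their $n_0$ laws satisfies the hypotheses. Expanding its $n_0$th multiplicative convolution power gives a sum of nonnegative Fourier coefficients, one of which is $n_0^{-n_0}$ times the expectation we need.

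\begin{lemma}\label{lem:decay}
There is $b_2$ such that if $|\xi|\ge r^{-b_2}$ and $H$ is a string of length at least $\log_{1/r}|\xi|$, then for every bounded map $\psi$ and $z\in\B_1$,
\[
|\E\,e^{i\xi\cdot\beta(\psi H,z)}|\le r^{\kappa/3}.
\]
\end{lemma}
\begin{proof}
Take $\kappa_1=\kappa^2$ in Theorem \ref{thm:HdS}. Put $k_1=n_0(k_0+3)+1$ and $j=\lfloor k_1^{-1}\log_{1/r}|\xi|\rfloor$. By taking $b_2$ large we may assume that $j$ is large. Write
\[
H=e\,H_*\,H',\qquad H'=e_{n_0}H_{n_0}\cdots e_1H_1,
\]
where $H_i$, $e_i$ and $H_*$ have lengths $k_0j$, $3j$ and $k_0$. Freeze $e$ and the $e_i$. Put $z_0=z$ and $z_i=e_i(0)$, and define the independent bounded variables
\[
A_i=r^{-(k_0+3)j}D(e_iH_i)(z_{i-1}),\qquad v=\beta(\psi eH_*,z_{n_0}).
\]
Let $\xi'=r^{(k_1-1)j}\xi$, so that $r^{-j}\le|\xi'|\le r^{-j-k_1}$. Each $e_i$ maps $\B_1$ to within $Cr^{3j}$ of $z_i$. The chain rule therefore gives
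\[
\xi\cdot\beta(\psi H,z)=\xi\cdot\beta(H',z)+v\cdot A_{n_0}\cdots A_1\xi'+O(r^j).
\]
The first term does not involve $H_*$. By Cauchy--Schwarz, with $v'$ an independent copy of $v$,
\[
|\E\,e^{i\xi\cdot\beta(\psi H,z)}|^2\le\E_{v,v'}\big|\E\,e^{i(v-v')\cdot A_{n_0}\cdots A_1\xi'}\big|+Cr^j .
\]
By Lemma \ref{lem:escape}, $|v-v'|\ge r^{1/\kappa}$ outside an event of probability $r^\kappa$. Off that event, the functional $A\mapsto(v-v')\cdot A\xi'$ has norm $\Delta^{-1}$ with $r^{2j}\le\Delta\le r^{j/2}$.

It remains to check that each $A_i$ satisfies the hypotheses of Theorem \ref{thm:HdS} at this scale. Given $\sigma\in[\Delta,1]$, put $j'=\lfloor\kappa\log_r\sigma\rfloor\le j$. Freeze all but the outermost $k_0j'$ maps of $H_i$ and apply Lemma \ref{lem:escape}. For every polynomial $P$ on $E$ as in that lemma we get
\[
\P(|P(A_i)|\le\sigma)\le r^{-1}\sigma^{\kappa^2}.
\]
This applies to affine functions with unit linear part. It also applies to $\det_E(\cdot-x)$, whose top degree part does not depend on $x$ and does not vanish on the cone $\CO$. For large $j$ both hypotheses follow, and the inner expectation is at most $\Delta^c\le r$.
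\end{proof}

\subsection{A gap for the derivative}
An irreducible unitary representation $\pi$ of $\CO$ is a character of $\R_{>0}$ times a representation of $\SO(d)$. Let $\lambda_\pi$ be its highest weight, a linear functional on the Lie algebra of $\CO$.

\begin{lemma}\label{lem:gap}
There is $b_1$ such that if $t=|\lambda_\pi|\ge r^{-b_1}$ and $H$ is a string of length at least $k_0+1+\log_{1/r}t$, then for every bounded map $\psi$ and $z\in\B_1$,
\[
\|\E\,\pi(D(\psi H)(z))\|\le r^{\kappa/7}.
\]
\end{lemma}
\begin{proof}
We first compare $\pi$ with characters. Let $v$ be a unit highest weight vector, and put
\[
\mathcal Jf(O)=(\dim\pi)^{1/2}\langle f,\pi(O)v\rangle,\qquad\lambda_O=\lambda_\pi\circ\mathrm{Ad}_O^{-1},\qquad O\in\SO(d).
\]
By Schur orthogonality, $\mathcal J$ is an isometry into $L^2(\SO(d))$. The Casimir eigenvalue is $t^2+O(t)$, so $\|d\pi(Z)v-i\lambda_\pi(Z)v\|\le Ct^{1/2}|Z|$. Expanding $\mathrm{Ad}_O^{-1}Z$ in a basis and using Schur orthogonality again, we get $\|\mathcal J\,d\pi(Z)-i\lambda_O(Z)\mathcal J\|\le Ct^{1/2}|Z|$. By Duhamel's formula,
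\begin{equation}\label{eq:coherent}
\|\mathcal J\pi(e^Z)-e^{i\lambda_O(Z)}\mathcal J\|\le Ct^{1/2}|Z|.
\end{equation}

Put $j=\lfloor\frac34\log_{1/r}t\rfloor$ and write $H=H_2\,e\,H_1$, where $H_1$ has length $k_0$ and $e$ has length $j$. Freeze $e$. Put
\[
w=eH_1(z)-e(0),\qquad\beta=\beta(\psi H_2,e(0)).
\]
These variables are independent, and $|w|\le Cr^j$. The Taylor expansion of a M\"obius map gives
\[
D(\psi H_2)(e(0)+w)=D(\psi H_2)(e(0))\exp\big(Z(\beta,w)+O(r^{2j})\big),
\]
where $Z(\beta,w)=(\beta\cdot w)\mathrm{Id}+w\beta^{\mathsf T}-\beta w^{\mathsf T}$. The matrices $Z(\beta,w)$ span the Lie algebra. Hence $\lambda_O(Z(\beta,w))=\beta\cdot B_Ow$ for a matrix $B_O$ of norm comparable to $t$.

Let $f$ be a unit vector. The function $f_1=\mathcal J\pi(D(eH_1)(z))f$ has unit norm and depends only on $H_1$. By \eqref{eq:coherent},
\[
\|\E\,\pi(D(\psi H)(z))f\|\le\Big(\int\E_{H_2}\big|\E_{H_1}e^{i\beta\cdot B_Ow}f_1(O)\big|^2dO\Big)^{1/2}+Ctr^{2j}+Ct^{1/2}r^j .
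\]
The last two terms are at most $r$ if $b_1$ is large. Expand the square and apply Schur's test. With $w'$ an independent copy of $w$, the integral is at most
\[
\sup_{O,w}\ \E_{w'}\big|\E_{H_2}e^{i\beta\cdot B_O(w-w')}\big| .
\]
By Lemma \ref{lem:escape}, outside an event of probability $r^\kappa$ we have
\[
C^{-1}tr^{j+1/\kappa}\le|B_O(w-w')|\le Ctr^j .
\]
Since $tr^j\ge t^{1/4}$, Lemma \ref{lem:decay} applies to this frequency when $b_1$ is large. The integral is therefore at most $r^\kappa+r^{\kappa/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spread}}
Choose integers $L\ge k_0+b+4$ and $n\ge7d^2(b+3)/\kappa$, and put $M=2nL$. Write
\[
g_M\cdots g_1=e_nH_n\cdots e_1H_1
\]
with all strings of length $L$, and freeze the $e_i$. Let $s_0=(z_0,\alpha_0)$ and $z_i=e_i(0)$. The matrices $A_i=r^{-2L}D(e_iH_i)(z_{i-1})$ are independent. By \eqref{eq:step}, the state $s_M$ lies within $Cr^L$ of $(z_n,A_n\cdots A_1\alpha_0)$.

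Let $\nu$ be the law of $A_n\cdots A_1\alpha_0$, and let $\chi$ be the heat kernel on $\CO$ at time $r^{2b+4}$. Since $F$ is $r^{-b}$-Lipschitz,
\[
\E\,F(s_M)\le\|\nu*\chi\|_\infty\int F(z_n,\alpha)\,d\alpha+Cr^2 .
\]
We estimate $\|\nu*\chi\|_\infty$ by Fourier inversion. The representations with $|\lambda_\pi|\le t$ have total Plancherel mass at most $Ct^{d^2}$, counting each with multiplicity $(\dim\pi)^2$. So those with $|\lambda_\pi|\le r^{-b_1}$ contribute at most $Cr^{-b_1d^2}$. Those with $|\lambda_\pi|\ge r^{-b-3}$ contribute at most $1$, because of $\chi$. In between, Lemma \ref{lem:gap} gives $\|\pi(\nu)\|\le r^{n\kappa/7}$, and the contribution is at most $C$. The proposition follows with $b_0=b_1d^2+1$. \qed

\section{The fourth moment estimate}\label{sec:split}

This section proves Proposition \ref{prop:split}. Fix a grid cube $Q$ of side $\rho^{-2p}$ with corner $y_Q$. For $y\in Q$ put $\bar y_j=y_j-\rho^{j-1}y_Q$, and let $T=T(s)$ be the matrix
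\begin{equation}\label{eq:T}
T(y,\mb a)=\prod_{j=1}^{2p}U_j(s_{j-1},a_j,y_j)\,e^{ix_j\cdot\bar y_j}.
\end{equation}
As in \eqref{eq:Tj}, we have $T=T_1\cdots T_{2p}$ with $\|T_j\|^2\le\omega_j$. Let $\mb 1_y$ be the standard basis vector at $y$, and put $\tau=\rho^{p+d+1}$.

\begin{lemma}\label{lem:fourth}
For every state $s$ and every $y^0\in Q$, averaging over the Lie algebra of $\CO$,
\[
\fint_{|Z|\le\tau}\big\|T(e^Zs)T(e^Zs)^*\mb 1_{y^0}\big\|^2\,dZ\le C\rho^{3\eta}\Omega .
\]
\end{lemma}

\subsection{Proof of Lemma \ref{lem:fourth}}
\subsubsection{Isolating the phase}
Put
\[
x'=\sum_{j\le p}\rho^{j-1}x_j,\qquad\zeta=\rho^{-p}\bar y_{p+1},\qquad q_j=\bar y_j-\rho^{j-1}\zeta\quad(j\le p).
\]
Let $S_j$ be $T_j$ with $\bar y_j$ replaced by $q_j$ in the phase. This multiplies the columns of each block by unimodular numbers, so $\|S_j\|=\|T_j\|$. Then
\[
T=S\,e^{ix'\cdot\zeta}R,\qquad S=S_1\cdots S_p,\qquad R=T_{p+1}\cdots T_{2p},
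\]
where $e^{ix'\cdot\zeta}$ multiplies functions of $(a_1,\dots,a_p,\zeta)$. The operator $S$ is block diagonal in $\zeta$, and $R$ is block diagonal in $(a_1,\dots,a_p)$. Let $\zeta^0$ be the value of $\zeta$ at $y^0$. It follows that
\begin{equation}\label{eq:TT}
TT^*\mb 1_{y^0}=S\big(e^{ix'\cdot(\zeta-\zeta^0)}u\big),\qquad u=R(SR)^*\mb 1_{y^0}.
\end{equation}
Put $\Omega'=\omega_1\cdots\omega_p$ and $\Omega''=\Omega/\Omega'$. The rows of $SR$ have norm at most $1$, so $\|S\|^2\le\Omega'$ and $\|u\|^2\le\Omega''$.

Now replace $s$ by $e^Zs$. Each $s_j$ and $x_j$ is multiplied by $e^Z$. The frequencies $q_j$ for $j\le p$, and $\bar y_j$ for $j>p$, are at most $C\rho^{-p}$. So the entries of the factors of $S$ and $R$ change by at most $C\tau\rho^{-p}$. Their blocks have at most $C\rho^{-d}$ rows and nonzero columns, so each factor changes by at most $C\rho$ in norm. By telescoping, using $\omega_j\ge1$, the operators $S$ and $R$ change by at most $C\rho\,\Omega'^{1/2}$ and $C\rho\,\Omega''^{1/2}$. In the same way each row of $SR$ changes by at most $C\rho$. Up to an error $C\rho^2\Omega$, we may therefore keep $S$ and $u$ fixed in \eqref{eq:TT} and only replace $x'$ by $e^Zx'$.

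\subsubsection{Nearby frequencies}
The values with $|\zeta-\zeta^0|\le\rho^{1-2p}$ involve at most $C$ values of $y_{2p}$. Fixing $y_{2p}$ leaves a single row in each block of $T_{2p}$, which then has norm at most $1$. So these $\zeta$ contribute at most
\[
C\,\Omega'\,\Omega''/\omega_{2p}\le C\rho^{3\eta}\Omega .
\]

\subsubsection{Distant frequencies}
Fix $\zeta$ with $|\zeta-\zeta^0|>\rho^{1-2p}$. Let $S_\zeta$ and $u_\zeta$ be the corresponding block of $S$ and component of $u$. The phase is $x'\cdot\xi$, where $\xi=e^{Z^{\mathsf T}}(\zeta-\zeta^0)$. The orbits of $\CO$ in $\R^d\setminus\{0\}$ are open. Hence the law of $\xi$ is at most $C$ times the uniform law on a ball $\mathcal B$ of radius
\[
C\tau|\zeta-\zeta^0|\ge\rho^{d+2-p}=\rho^{-1}.
\]
Split $u_\zeta=\sum_au_\zeta^a$ according to the first letter $a=a_1$, and put
\[
\Phi_a(\xi)=S_\zeta(e^{ix'\cdot\xi}u^a_\zeta).
\]
This vector valued function of $\xi$ has its frequencies within $C\rho$ of $x(s,a)$. Choose $\chi$ with $|\chi|\ge1$ on $\mathcal B$, with $\|\chi\|_2^2\le C|\mathcal B|$, and with $\supp\hat\chi\subset\B_\rho$. By Lemma \ref{lem:geom}(a), the Fourier supports of the functions $\chi\Phi_a$ have bounded overlap. Plancherel's theorem gives
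\[
\fint_{\mathcal B}\Big\|\sum_a\Phi_a(\xi)\Big\|^2d\xi\le C\sum_a\sup_\xi\|\Phi_a(\xi)\|^2 .
\]
Fixing $a_1$ leaves a single column in each block of $S_1$. Therefore
\[
\|\Phi_a(\xi)\|^2\le\col(U_1)\,\omega_2\cdots\omega_p\,\|u_\zeta^a\|^2\le\rho^{3\eta}\Omega'\|u^a_\zeta\|^2 .
\]
Summing over $a$ and $\zeta$ gives $C\rho^{3\eta}\Omega$. Since $3\eta\le2$, the lemma follows. \qed

\subsection{Proof of Proposition \ref{prop:split}}
Put $P=TT^*/(\rho^\eta\Omega)$ and
\[
T^\flat=(1+P)^{-1}T,\qquad T^\sharp=P(1+P)^{-1}T .
\]
Define $U^\flat$ and $U^\sharp$ on $Q$ by dividing these matrices entrywise by the phase in \eqref{eq:T}. Each of $T^\flat$ and $T^\sharp$ is $T$ multiplied on the left by a contraction. Each is also $T$ multiplied on the right by a contraction, namely the same function of $T^*T$. So the norms of rows and of columns do not increase, and zero columns stay zero. In particular $U^\flat$ and $U^\sharp$ are weights.

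The matrix $T(s)$ has at most $C\rho^{-2pd}$ rows and nonzero columns. By Lemma \ref{lem:geom}(b), its entries are $C\rho^{-2p}$-Lipschitz in $s$. This gives (i).

By the spectral theorem $\|T^\flat\|^2\le\rho^\eta\Omega$. The matrix defining $\op(U^\flat)$ differs from $T^\flat$ by unimodular column factors and by $2p$ multipliers as in Lemma \ref{lem:schur}. This gives (ii).

Finally, $P^2(1+P)^{-2}\le P$. Hence the row of $T^\sharp$ at $y$ has squared norm at most
\[
F_y(s):=\min\big(1,\ \rho^{-\eta}\Omega^{-1}\|T(s)T(s)^*\mb 1_y\|^2\big).
\]
This function is $\rho^{-C_d}$-Lipschitz and is supported in $\cS_0$. The set of $\alpha$ with $\alpha s\in\cS_0$ has bounded measure. Covering it by $\tau$-balls and applying Lemma \ref{lem:fourth} gives (iii). \qed

\section{Finishing the proofs}\label{sec:finish}

\subsection{A discrete estimate}\label{sec:discrete}
For finite sets $X,Y\subset\R^d$, let $\mathcal M(X,Y)$ be the norm of the matrix $(e^{ix\cdot y})$. It is unchanged by translating either set.

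\begin{lemma}\label{lem:discrete}
Let $\varepsilon>0$, let the ratio $r$ be small enough, and put $R=r^{-m}$. Suppose that
\begin{itemize}
\item $X\subset\lambda\Lambda$ for some $\lambda\ge1$, and $X$ is $R^{-1}$-separated with diameter at most $1$,
\item $Y\subset\Z^d\cap[0,R)^d$, and each grid cube of side $r^{-j}$ contains at most $N_j$ grid cubes of side $r^{1-j}$ that meet $Y$.
\end{itemize}
Then $\mathcal M(X,Y)^2\le C(r)R^\varepsilon\prod_{j=1}^m\max(r^{-\delta},N_j)$.
\end{lemma}
\begin{proof}
By convex cocompactness, every point $(z,t)$ with $z\in\Lambda$ and $t\le1$ is within bounded distance of $\Gamma o$. Let $g$ be the dilation by $\lambda$. For $x\in X$ and $0\le j\le m$, choose $u_j\in\Gamma$ with $gu_jo$ at bounded distance from $(x,r^j)$. We can take $u_0$ independent of $x$. Put $s=Ngu_0$ and $a_j=u_{j-1}^{-1}u_j$. Then for some $C_2=C_2(\Gamma)$,
\[
C_2^{-1}\le t(s_j)\le C_2,\qquad|x_j|\le C_2,\qquad x(s,\mb a)=x-x(gu_0)+O(R^{-1}).
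\]
We fix $C_0=4C_2$. The map $x\mapsto\mb a$ is at most $C$ to one.

Let $\chi(s,a)\in[0,1]$ be Lipschitz in $s$, supported on $r$-admissible pairs, and equal to $1$ on pairs that obey the above bounds. Put
\[
W_j(s,a,y)=C^{-1}r^{\delta/2}\chi(s,a)\,1_{\lfloor r^{j-1}Y\rfloor}(y).
\]
By Lemma \ref{lem:geom}(a), these weights satisfy \eqref{eq:class} with $c_j=\max(1,r^\delta N_j)$ and $A=A(r)$. Their product equals $C^{-m}R^{-\delta/2}$ at the words above and at $y\in Y$. By Lemma \ref{lem:schur} and Theorem \ref{thm:weights},
\[
\mathcal M(X,Y)^2\le C(r)\,C^{2m}R^{\delta+\varepsilon/2}\prod_jc_j .
\]
For small $r$ we have $C^{2m}\le R^{\varepsilon/2}$.
\end{proof}

\begin{corollary}\label{cor:discrete}
Let $R,\lambda\ge1$. Let $X\subset\lambda\Lambda$ have diameter $\lesssim1$ and separation $\gtrsim R^{-1}$. Let $Y$ have diameter $\lesssim R$, separation $\gtrsim1$, and dimension at most $\delta'$. Then $\mathcal M(X,Y)^2\lesssim_\varepsilon R^{\max(\delta,\delta')+\varepsilon}$.
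\end{corollary}
\begin{proof}
Split $X$ and $Y$ into boundedly many parts, and round $Y$ to the lattice using Lemma \ref{lem:schur}. Then apply Lemma \ref{lem:discrete} with $N_j=CC_{Y}r^{-\delta'}$ and $r$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:FUP}}
Let $X\subset\Lambda$ be a maximal $h$-separated set, and let $Y\subset\mb Y$ be a maximal $1$-separated set. Then $\mb X\subset X+\B_{2h}$ and $\mb Y\subset Y+\B_2$. Write the integral $\iint e^{ix\cdot\xi}f_1(x)f_2(\xi)$ over $\mb X\times\mb Y$ as an integral, over $(v,v')\in\B_{2h}\times\B_2$, of sums over $(X+v)\times(Y+v')$. By Cauchy--Schwarz it is at most $Ch^{d/2}\mathcal M(X,Y)\|f_1\|_2\|f_2\|_2$. Now apply Corollary \ref{cor:discrete} with $R=h^{-1}$. \qed

\subsection{Proof of Theorem \ref{thm:gap}}
View $\Lambda$ as a subset of $\mathbb S^d$, and let $\Lambda(\sigma)$ be its $\sigma$-neighborhood. For $\chi$ smooth and supported off the diagonal, put
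\[
\mathcal B_\chi f(x)=(2\pi h)^{-d/2}\int_{\mathbb S^d}|x-y|^{2i/h}\chi(x,y)f(y)\,dy .
\]

\begin{theorem}[Dyatlov--Zahl {\cite[Theorem 3]{DZ}}]\label{thm:DZ}
Suppose that for each $\varepsilon>0$ there is $\varrho\in(0,1)$ such that, for all $\chi$ and $C_1$,
\[
\|1_{\Lambda(C_1h^\varrho)}\mathcal B_\chi1_{\Lambda(C_1h^\varrho)}\|_{L^2\to L^2}=O(h^{\beta-\varepsilon}).
\]
Then for each $\varepsilon>0$ there are finitely many resonances with $\Re s>\frac d2-\beta+\varepsilon$.
\end{theorem}

We verify the hypothesis with $\beta=(d-\delta)/2$. Use stereographic projection, a partition of unity, and Fourier series for $\chi$. This reduces us to the kernel $h^{-d/2}e^{i\Phi(x,y)/h}$, where $\Phi=2\log|x-y|$ and $x,y$ lie in two well separated balls of diameter at most $1$. The mixed Hessian of $\Phi$ is invertible there.

For $\sigma,\tau\le1$ with $\sigma\tau\ge h$, let $\mathcal N(\sigma,\tau)$ be the supremum of the norms of $(e^{i\Phi(x,y)/h})_{x\in X,\,y\in Y}$. Here $X$ and $Y$ are subsets of $\Lambda$ in the two balls, with diameters at most $2\sigma$ and $2\tau$, which are $h/\tau$-separated and $h/\sigma$-separated respectively. We show that
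\begin{equation}\label{eq:N}
\mathcal N(1,1)\lesssim_\varepsilon h^{-\delta/2-\varepsilon},
\end{equation}
uniformly when $\Phi$ is replaced by small translates. Averaging over shifts in $\B_{Ch^\varrho}$ as in the previous proof then gives the norm bound $h^{\varrho d-d/2-\delta/2-\varepsilon}$. This suffices for $\varrho$ close to $1$.

We first claim that
\begin{equation}\label{eq:submult}
\mathcal N(\sigma,\tau)\le C\,\mathcal N(\sigma,\tau')\,\mathcal N(\sigma',\tau)\qquad\text{if }\sigma'\le\sigma,\quad\tau'\le\tau,\quad\sigma'\tau'=h .
\end{equation}
Assign to each $x\in X$ a point $\bar x$ within distance $\sigma'$, taken from a maximal $\sigma'$-separated subset of $X$. Define $\bar y$ in the same way using $\tau'$. Then
\[
\Phi(x,y)=\Phi(x,\bar y)-\Phi(\bar x,\bar y)+\Phi(\bar x,y)+h\,\Psi_{\bar x,\bar y}\Big(\frac{x-\bar x}{\sigma'},\frac{y-\bar y}{\tau'}\Big),
\]
where $\Psi_{\bar x,\bar y}$ is bounded in $C^\infty$. Cut off $e^{i\Psi}$ and expand it in a Fourier series. The coefficients are bounded by a summable sequence, uniformly in $(\bar x,\bar y)$. Up to unimodular row and column factors, each term is a product of three operators. The first is block diagonal in $\bar y$, with blocks $(e^{i\Phi(\bar x,y)/h})$ of norm at most $\mathcal N(\sigma,\tau')$. The second is diagonal in $(\bar x,\bar y)$. The third is block diagonal in $\bar x$, with blocks $(e^{i\Phi(x,\bar y)/h})$ of norm at most $\mathcal N(\sigma',\tau)$. This proves \eqref{eq:submult}.

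Fix a large integer $m$ and put $R=h^{-1/m}$. Iterating \eqref{eq:submult} gives
\[
\mathcal N(1,1)\le C^m\prod_{j=0}^{m-1}\mathcal N(R^{-j},hR^{j+1}).
\]
The first and last factors are at most $CR^\delta$, by counting points. In the other factors $\sigma,\tau\le R^{-1}$ and $\sigma\tau=hR$. Fix $(x_0,y_0)\in X\times Y$ and let $\mathsf H$ be the mixed Hessian there. Up to a function of $x$ and a function of $y$, the phase $\Phi/h$ equals $(x-x_0)\cdot\mathsf H(y-y_0)/h$ plus a function that is bounded in $C^\infty$ in the variables $((x-x_0)/\sigma,(y-y_0)/\tau)$. We remove the last term by Fourier series. Corollary \ref{cor:discrete} applies to the sets $\sigma^{-1}X$ and $\sigma h^{-1}\mathsf HY$ with $\delta'=\delta$, and bounds the factor by $C_\varepsilon R^{\delta/2+\varepsilon}$. Hence $\mathcal N(1,1)\le C_{m,\varepsilon}h^{-\delta/2-\varepsilon-\delta/m}$, which proves \eqref{eq:N}. \qed

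\subsection{Proof of Theorem \ref{thm:restr}}
Let $Y$ be a finite set with at most one point in each unit lattice cube, and let $\|f\|_{L^2(\mu)}=1$. We first show that
\begin{equation}\label{eq:local}
\sum_{y\in Y}|\widehat{f\mu}(y)|^2\lesssim_\varepsilon(1+\diam Y)^\varepsilon\,|Y|^{1-\delta/d}.
\end{equation}
We may assume $Y\subset[0,R)^d$, where $R=r^{-m}$ is comparable to $1+\diam Y$. Partition $\Lambda$ into sets of diameter $O(R^{-1})$ around the points of an $R^{-1}$-net $X$. Each has measure $O(R^{-\delta})$. Expanding the exponential on each set, as in Lemma \ref{lem:schur}, bounds the left side of \eqref{eq:local} by $CR^{-\delta}\mathcal M(X,\lfloor Y\rfloor)^2$.

Sort the grid cubes of side $r^{-1}$ by the dyadic size of their number of points of $\lfloor Y\rfloor$. Within each class repeat this at the next scale, and so on. This partitions $\lfloor Y\rfloor$ into at most $(C\log r^{-1})^m$ sets, each satisfying the hypothesis of Lemma \ref{lem:discrete} with $1\le N_j\le r^{-d}$ and $\prod N_j\le2^m|Y|$. Since $\max(1,r^\delta N_j)\le N_j^{1-\delta/d}$, taking $r$ small proves \eqref{eq:local}.

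To remove the dependence on the diameter we argue as in Tao's epsilon removal lemma \cite{Tao}. Baker, Khalil and Sahlsten \cite{BKS} proved that for every Zariski dense convex cocompact group there is $c>0$ with $|\hat\mu(\xi)|\le C|\xi|^{-c}$. The best constant in \eqref{eq:local} is the norm of the matrix $(\hat\mu(y-y'))_{y,y'\in Y}$. Join two points of $Y$ if their distance is at most $|Y|^{1/c}$. The resulting clusters have diameter at most $|Y|^{1+1/c}$, and entries between different clusters are at most $C/|Y|$. Applying \eqref{eq:local} to each cluster gives
\[
\sum_{y\in Y}|\widehat{f\mu}(y)|^2\lesssim_\varepsilon|Y|^{1-\delta/d+\varepsilon}.
\]
So the number of unit cubes on which $|\widehat{f\mu}|$ exceeds $\lambda$ is $O_\varepsilon(\lambda^{-2/(\delta/d-\varepsilon)})$. Since $\widehat{f\mu}$ is bounded, the theorem follows. \qed

\appendix
\section{Auxiliary results}\label{sec:app}

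\subsection{Proof of Lemma \ref{lem:geom}}\label{sec:geom}
Write $s=Ng$ with $x(g)=0$, so that $g$ is bounded. If $(s,a)$ is $r$-admissible, then $gao$ lies over the bounded point $x(s,a)$ at height comparable to $r$. This gives $|a|=\log(1/r)+O(1)$. If $x(s,a)$ is confined to an $r$-ball, then $gao$ is confined to a hyperbolic ball of bounded radius. Part (a) follows from discreteness and the orbit count.

For (b), write $ga=nrg'$ with $n\in N$ and $x(g')=0$, so that $n$ and $g'$ are bounded. The states near $s$ are $Nnun^{-1}g$, where $u$ is close to the identity in the stabilizer of $0\in\R^d$. We have $nun^{-1}ga=nurg'$, so the new state is $N(r^{-1}ur)g'$. Conjugation by $r^{-1}$ fixes $\CO$ and contracts the special conformal maps, so this is Lipschitz in $u$, uniformly in $r$. The point $x(nurg')$ is also Lipschitz in $u$, because $u$ acts smoothly on bounded parts of the closed half space.

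For (c), the points $ga_1\cdots a_jo$ lie within bounded distance of the vertical line through $ga_1\cdots a_no$, at heights comparable to $r_1\cdots r_j$. So $a_1\cdots a_jo$ is within bounded distance of the point of the segment $[o,a_1\cdots a_no]$ at distance $\log(1/(r_1\cdots r_j))$ from $o$. This leaves at most $C$ choices for each $j$. \qed

\subsection{Proof of Proposition \ref{prop:examples}}
Put $n=d+2$, and let $\mathbb F_k$ be the free group of rank $k$. A non-elementary subgroup of $G$ which is not Zariski dense preserves a proper totally geodesic subspace, so it acts reducibly on $\C^n$. Irreducibility is unaffected by field embeddings. The field $\mathbb Q(\sqrt[3]2)$ has a real place and a complex place. By the Cayley transform, matrices over this field are dense in $G\times\SO(n,\C)$. The Schottky condition is open. It is therefore enough to find a nonempty open set of representations $\mathbb F_k\to\SO(n,\C)$ which are irreducible on every noncyclic subgroup.

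Suppose $n=4$. Take $\rho_1\otimes\rho_2$, where $\rho_1$ and $\rho_2$ are Schottky representations in $\SL_2(\C)$ and every nontrivial element has translation length at least twice as large under $\rho_1$ as under $\rho_2$. Replacing the generators of $\rho_1$ by high powers gives an open set of such pairs. On a noncyclic subgroup both factors are Zariski dense in $\SL_2(\C)$, and they are not projectively conjugate. By Goursat's lemma the tensor product is irreducible.

Suppose $n\ne4$, and put $l=\lfloor(n-1)/2\rfloor$. Consider isotropic flags $\mathcal F_1\subset\dots\subset\mathcal F_l$ in $\C^n$. Two opposite flags $\mathcal F,\mathcal F'$ determine $2l$ lines, and a torus $\mathbb T(\mathcal F,\mathcal F')$ of rank $l$ which scales these lines and fixes their orthogonal complement. Call three pairwise opposite flags \emph{good} if their three tori have no common proper invariant subspace. This is a Zariski open condition on an irreducible variety, and we claim that it is nonempty.

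For odd $n$, take three osculating flags of the rational normal curve. Their tori generate a group containing the irreducible image of $\SL_2(\C)$. For even $n$, start from such a triple in a nondegenerate hyperplane. Its only proper invariant subspaces are the hyperplane and the orthogonal line. So a nearby triple which is not good has an invariant anisotropic line. That line is fixed by the tori, hence orthogonal to the three spaces $\mathcal F_l$. But three generic isotropic $l$-planes span $\C^n$, because $n=2l+2$ and $l\ge2$. This proves the claim.

Choose a flag $\mathcal F(a)$ for each generator and inverse generator $a$, so that all triples are good. Let $\rho(a)\in\mathbb T(\mathcal F(a),\mathcal F(a^{-1}))$ contract very strongly towards $\mathcal F(a)$. Apply ping-pong in the exterior powers $\bigwedge^j\C^n$ for $j\le l$, as in \cite{Benoist}. For $\rho$ and all nearby representations, every cyclically reduced word $w=a\cdots b^{-1}$ is proximal in these spaces, with attracting and repelling flags close to $\mathcal F(a)$ and $\mathcal F(b)$. Its $l$ largest and $l$ smallest eigenvalues are simple. So any subspace invariant under $\rho(w)$ is invariant under the torus of these two flags.

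Finally let $\Gamma'\subset\mathbb F_k$ be noncyclic. Its minimal subtree in the Cayley tree has a vertex of degree at least three. After conjugation this vertex is the identity, with edges $a,b,c$. Each pair of these edges lies on the axis of an element of $\Gamma'$. A subspace invariant under $\Gamma'$ is then invariant under three tori close to those of the good triple $\mathcal F(a),\mathcal F(b),\mathcal F(c)$. By compactness of the Grassmannian it cannot be proper. \qed

\end{document}
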